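\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\vp}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\nm}[1]{|#1|_\natural}
\DeclareMathOperator{\dist}{dist}

\title[Optimal stability of Fourier phase retrieval]{The optimal stability of Fourier phase retrieval for random images}
\author{Claude}
\date{Autonomous unpublished manuscript}

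\begin{document}

\begin{abstract}
Let $d\geq2$, and let $f$ be an array on $\Lambda=\{-n,\dots,n\}^d$ with independent standard complex Gaussian entries. Let $\kappa(f)$ be the least constant such that
\[
\dist(g,[f])\leq\kappa(f)\,\big\||\widehat g|-|\widehat f|\big\|_{L_2}\qquad\text{for all } g\in\C^\Lambda,
\]
where $[f]$ consists of the unimodular multiples of $f$ and of its conjugate reflection. We prove that $\kappa(f)=n^{1/2+o(1)}$ with high probability. Hence $n^{-1/2+o(1)}$ is the critical relative noise level for recovering a typical image from a single unmasked diffraction pattern, in every dimension $d\ge2$.

We also describe the approximate solutions above this level. Every image that fits the data up to a relative error $\eta$ is, up to an error $n^{o(1)}\eta$, the sum of a blurred copy of $f$ and a blurred copy of its reflection, and we bound the width of the blur.
\end{abstract}

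\maketitle
\tableofcontents

\section{Introduction}

In coherent diffraction imaging one measures the modulus of the Fourier transform of an object and tries to reconstruct the object from this information and from its support. In the standard discrete model the object is an array $f\in\C^\Lambda$, where $\Lambda=\{-n,\dots,n\}^d$, and the measurement is $|\widehat f|$, where
\[
\widehat f(\theta)=\sum_{k\in\Z^d}f_ke^{ik\cdot\theta},\qquad\theta\in\T^d.
\]
We extend arrays by zero outside $\Lambda$, give $\T^d$ its Haar probability measure, and write $\|\cdot\|$ for the norms of $\ell_2(\Z^d)$ and $L_2(\T^d)$. The measurement does not distinguish $f$ from its unimodular multiples or from its \emph{twin} $f^*_k=\overline{f_{-k}}$. We therefore set
\[
\dist(g,[f])=\min_{|\lambda|=1}\min\big\{\|g-\lambda f\|,\|g-\lambda f^*\|\big\},
\]
and define the \emph{stability constant} $\kappa(f)\in[0,\infty]$ to be the best constant in
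\begin{equation}\label{SPR}
\dist(g,[f])\leq\kappa(f)\,\big\||\widehat g|-|\widehat f|\big\|\qquad\text{for all }g\in\C^\Lambda.
\end{equation}
The purpose of this article is to determine the order of growth of $\kappa(f)$ for a typical $f$.

\subsection{Motivation and earlier work}
An inequality of the form \eqref{SPR} for the Fourier transform is the first motivating example in the work of Freeman, Oikhberg, Pineau and Taylor \cite{FOPT} on stable phase retrieval in function spaces. They construct many subspaces on which stability holds uniformly. The subspace that comes from a support constraint is not one of these, since it contains products of polynomials, and a factor can be replaced by its twin. One must instead ask for stability at a given $f$ against all competitors $g$, in the spirit of \cite{AAFG}.

For $d=1$ a generic array has exponentially many inequivalent competitors with the same data. For $d\geq2$ almost every polynomial is irreducible, so almost every $f$ is determined by $|\widehat f|$. This is the classical theorem of Bruck and Sodin \cite{BS} and Hayes \cite{Hayes}; see \cite{Fan,GKR} for later developments. Irreducibility alone gives no useful estimate for $\kappa(f)$. Indeed, Barnett, Epstein, Greengard and Magland \cite{BEGM} showed that the problem is in general ill-posed, for instance when the support constraint is loose or the image is a convolution with a symmetric kernel. They traced the difficulty to linear combinations of translates of $f$. A second difficulty is familiar from computations: iterative algorithms stagnate at images whose transform follows $\widehat f$ on one region and $\widehat{f^*}$ on another \cite{FW,GF}.

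The available stability theorems mostly concern other measurements, such as random vectors \cite{CSV}, several random masks \cite{CLS,HL}, or the Gabor transform \cite{GR,BDPTR}. For the unmasked Fourier transform there are estimates with additional error terms \cite{St}, and results for special classes such as unions of intervals \cite{XX} and sparse periodic signals \cite{ZZ}. We know of no published bound for the typical size of $\kappa(f)$ that is polynomial in $n$.

\subsection{An overview of the results}
Throughout, $d\geq2$, $N=(2n+1)^d$, and the entries of $f\in\C^\Lambda$ are independent, circularly symmetric complex Gaussians with $\E|f_k|^2=1/N$. Thus $\|f\|$ is close to one. To treat errors in magnitude and in intensity together, we measure the misfit of $g$ by
\[
\eta(g)=\Big\|\min\Big\{\big||\widehat g|-|\widehat f|\big|,\ \big||\widehat g|^2-|\widehat f|^2\big|\Big\}\Big\|.
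\]

\begin{theorem}\label{main}
Let $d\geq2$ and $\vp,A>0$. For all sufficiently large $n$, with probability at least $1-n^{-A}$,
\[
\dist(g,[f])\leq n^{1/2+\vp}\,\eta(g)\qquad\text{for all }g\in\C^\Lambda.
\]
In particular, $\kappa(f)\leq n^{1/2+\vp}$. Conversely, $\kappa(f)\geq n^{1/2}$ with probability tending to one.
\end{theorem}

The competitor $g$ need not be close to $f$ or satisfy any a priori bound. Consequently, if the data are corrupted by an arbitrary error of norm $\delta$, every image that fits them to within $\delta$ is within $2n^{1/2+\vp}\delta$ of $[f]$. On the other hand, the proof of the lower bound gives an image at distance at least one from $[f]$ whose data differ from those of $f$ by at most $n^{-1/2}$. The theorem also applies to finitely many measurements. The $L_2$ norm of $|\widehat g|^2-|\widehat f|^2$ equals its root mean square over the usual doubly oversampled grid of $(4n+1)^d$ points.

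Our second result remains informative when the noise is far above $n^{-1/2}$. It says that the two difficulties described above, mixtures of translates and mixtures with the twin, are the only ones. We write $|k|=\max_j|k_j|$.

\begin{theorem}\label{structure}
Let $d\geq2$ and $\vp,A>0$. There is $c>0$ such that for all sufficiently large $n$, with probability at least $1-n^{-A}$, the following holds. For every $g\in\C^\Lambda$ there are arrays $u,v$ supported in $\{|k|\leq n^{1-c}\}$ with
\[
\|g-u*f-v*f^*\|\leq n^{\vp}\eta(g),\qquad
\sum_k|k|\big(|u_k|^2+|v_k|^2\big)\leq n^{1+\vp}\eta(g)^2.
\]
\end{theorem}

Thus the blurring kernels essentially live within $n^{1+o(1)}\eta^2$ pixels of the origin. This matches the simplest example: translating $f$ by $j\le n$ pixels and restricting to $\Lambda$ gives $\eta^2=O(j/n)$.

We now outline the proof. After rescaling, $\widehat f$ becomes an entire function $F$ that oscillates on the unit scale. If $|G|$ is close to $|F|$ on the real subspace, then either $G$ or its twin nearly vanishes on each small piece of the complex zero set of $F$. Using the zero set in this way goes back to the zero-sheet methods of \cite{IL,LFB}. In Section~\ref{local} we prove that, in a window whose size is a tiny power of $n$, the zero set is quantitatively connected, even when a bounded number of singular points is present. The same alternative therefore holds throughout the window. It follows that $G$ is close there to a polynomial multiple of $F$ or of its twin, with an error that is \emph{linear} in the local misfit. The connectedness proof adapts the $\db$-proof of Hartogs' extension theorem \cite[Theorem 2.3.1]{Hor}.

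In Section~\ref{random} we show that all windows satisfy the required hypotheses simultaneously. We also show that any blur of $f$ and $f^*$ must leak out of $\Lambda$, by an amount comparable at least to the $H^{1/2}$ seminorms of $\widehat u$ and $\widehat v$ divided by $\sqrt n$. This step produces the exponent $1/2$, and it plays the role that Poincar\'e inequalities play for the Gabor transform in \cite{GR}. Section~\ref{proofs} combines the two ingredients, and Section~\ref{open} lists some questions that we leave open.

\section{Preliminaries}\label{prelim}

\subsection{Notation and parameters}
Fix $d\geq2$, $A>0$ and $0<\vp<1/2$. We always assume that $n$ is sufficiently large. Constants $C,c>0$ may change from line to line and may depend on all fixed parameters, but not on $n$. The numbered constants $C_0,\dots,C_3\geq3$, which are specified in the proofs, depend only on $d$.

We use four small powers of $n$,
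\[
\gamma=n^{-\vp_1},\qquad\sigma=\tau^3=n^{-\vp_2},\qquad s=n^{-\vp_3},\qquad\rho=n^{\vp_4},
\]
and two positive integers $l,J$. They are chosen in the order $\vp_1,l,\vp_2,J,\vp_3,\vp_4$, with all $\vp_i>0$, so that
\begin{equation}\label{par}
\begin{gathered}
\gamma^{-C_1}\leq n^{\vp/4},\qquad\gamma^l\leq n^{-A-d-1},\qquad\sigma^{C_3l}\geq\gamma,\qquad J\geq2d(2d+1)l,\\
\tau^J\leq n^{-A-d-1},\qquad s^{C_3J}\geq\tau,\qquad\rho^{8J}\leq s^{-1}.
\end{gathered}
\end{equation}
Here $C_1=C_0+20$. In particular, $\gamma\ll\sigma\ll\tau\ll s\ll\rho^{-d-1}$.

On $\C^d$ we use the maximum norm, also for gradients. We write $B(p,r)$ for the closed polydisc of center $p$ and radius $r$, and put $B(r)=B(0,r)$ and $B(\Sigma,r)=\bigcup_{p\in\Sigma}B(p,r)$. For a function $G$ on a subset of $\C^d$, set
\[
G^*(z)=\overline{G(\bar z)},\qquad h(z)=\sum_j|\operatorname{Im}z_j|,\qquad\nm{G}(z)=|G(z)|e^{-h(z)}.
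\]
Let $\cB$ be the class of functions holomorphic near $B(2\rho)$ with $\nm G\leq1$ on $B(2\rho)$. By Cauchy's estimates, their derivatives of order at most two are bounded by $Ce^h$ on $B(2\rho-1)$.

To an array $g$ we associate the entire function $G(z)=\widehat g(z/n)$, which has period $2\pi n$ in each variable. Then $G^*$ corresponds to $g^*$. We write $\|G\|$ for the $L_2$ norm with respect to the normalized measure on a real period, so that $\|G\|=\|g\|$. If $g\in\C^\Lambda$, then $\nm G\leq\sqrt N\|g\|\leq n^d\|g\|$ on $\C^d$.

\subsection{Elementary estimates}

\begin{lemma}\label{graph}
Let $F\in\cB$, $p\in B(\rho)$ and $0<\lambda\leq1$.
\begin{enumerate}[(a)]
\item Suppose that $\nm F(p)+\nm{\partial_jF}(p)\geq\lambda$. Then $\nm F(p)\geq c\lambda\min\{\lambda,t\}$, where $t$ is the distance from $p$ to the nearest zero of $F$ on $p+\C e_j$. If $F(p)=0$, there is no other zero on this line within distance $c\lambda$.
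\item Suppose that $F(p)=0$ and $\nm{\nabla F}(p)\geq\lambda$. Then, for some $j$, the zero set contains the graph of a $C$-Lipschitz holomorphic function expressing $z_j$ in terms of the other coordinates, over a polydisc of radius $c\lambda$ about the projection of $p$. This graph contains all zeros in $B(p,c'\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivatives of $e^{-h(p)}F$ of order at most two are bounded by $C$ on $B(p,1)$. If $\nm F(p)\leq c\lambda^2$ in (a), then $\nm{\partial_jF}(p)\geq\lambda/2$. Comparison with the linear part and Rouch\'e's theorem give a zero on the line within distance $C\nm F(p)/\lambda$, and it is the only one within distance $c\lambda$. For (b), choose $j$ maximizing $|\partial_jF(p)|$, apply the same comparison on nearby parallel lines, and use the implicit function theorem.
\end{proof}

We use the following facts about polynomials $P,P'$ of degree at most $K$, with $\|P\|_r=\sup_{B(r)}|P|$ and $C=C(K,d)$. They follow from scaling and compactness:
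\begin{equation}\label{poly}
\|P\|_r\leq C\sup_{B(r/2)\cap\R^d}|P|,\qquad\|\nabla P\|_r\leq\frac Cr\|P\|_r,\qquad\|P\|_r\|P'\|_r\leq C\|PP'\|_r.
\end{equation}

For $x\in\R^d$, let $w_x(x')=(1+|x'-x|/\rho)^{-2d}$. Note that $\int_{\R^d}w_x\leq C\rho^d$.

\begin{lemma}\label{kernel}
Let $a\in\{1,2\}$, and let $G$ be a finite linear combination of exponentials $e^{it\cdot z}$ with $t\in[-a,a]^d$. Then
\[
|G(z)|\leq Ce^{ah(z)}\int_{\R^d}|G|\,w_x\qquad\text{for }x\in\R^d,\ z\in B(x,2\rho).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to one on $[-a,a]^d$ and supported in the $1/\rho$-neighborhood of this cube, with derivatives of order $j$ bounded by $C\rho^j$ for $j\le 2d$. Put $\mathcal K(z)=(2\pi)^{-d}\int\chi(t)e^{it\cdot z}\,dt$. Then $G(z)=\int G(x')\mathcal K(z-x')\,dx'$. Integration by parts gives $|\mathcal K(z)|\leq C(1+|z|/\rho)^{-2d}e^{(a+1/\rho)h(z)}$.
\end{proof}

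Finally, we recall two matrix concentration inequalities.

\begin{theorem}[{\cite[Theorems 4.1.1 and 5.1.1]{Tropp}}]\label{tropp}
\leavevmode
\begin{enumerate}[(a)]
\item Let $T$ be a linear combination of fixed complex $p\times q$ matrices with independent standard real Gaussian coefficients. If $v=\max\{\|\E T^*T\|,\|\E TT^*\|\}$, then $\PP(\|T\|\geq t)\leq(p+q)e^{-t^2/(2v)}$.
\item Let $Y$ be a sum of independent positive semidefinite $p\times p$ matrices, each of norm at most $b$. If $\mu=\lambda_{\min}(\E Y)$, then $\PP(\lambda_{\min}(Y)\leq\mu/2)\leq pe^{-\mu/(8b)}$.
\end{enumerate}
\end{theorem}

\section{Local theory}\label{local}

This section is deterministic. Consider the grid
\[
\Gamma=\big\{\sigma(a+\tfrac12)+i\sigma(b+\tfrac12):a,b\in\Z\big\}\cap\{|\zeta|\leq\rho\}.
\]
For $\Gamma'\subseteq\Gamma$, a \emph{$\Gamma'$-line in direction $j$} is a disc in $\C^d$ on which $|z_j|\leq\rho$ and the other coordinates are fixed elements of $\Gamma'$.

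\begin{definition}\label{regular}
A function $F\in\cB$ is \emph{regular} if the following conditions hold.
\begin{enumerate}[(R1)]
\item There is a set $\Sigma\subseteq B(\rho)$ of at most $J$ points such that $\nm F+\nm{\nabla F}\geq\tau$ on $B(\rho)\setminus B(\Sigma,s)$.
\item There is a set $\Gamma'\subseteq\Gamma$ with $|\Gamma\setminus\Gamma'|\leq J$ such that $\nm F\geq\gamma$ on $(\Gamma')^d$ and, on every $\Gamma'$-line in any direction $j$,
\[
\nm F+\nm{\partial_jF}\geq\gamma\qquad\text{and}\qquad\nm F+\nm{F^*}\geq\gamma.
\]
\end{enumerate}
\end{definition}

The exceptional points matter. We will need regularity in about $n^d$ windows at once, and with thresholds as large as $\tau$ and $\gamma$ we cannot exclude degeneracies in all of them.

For the rest of the section $F$ is regular, $Z$ is its zero set, and
\[
Z_0=\big(Z\cap B(\rho-1)\big)\setminus B(\Sigma,2s).
\]

\subsection{Connectedness of the zero set}

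\begin{theorem}\label{connected}
Suppose that $Z_0=Z_+\cup Z_-$, where any point of $Z_+$ is at distance greater than $\tau^2$ from any point of $Z_-$. Then the points of $Z\cap B(\rho^{1/4})$ at distance at least $1/\rho$ from $\Sigma$ either all belong to $Z_+$ or all belong to $Z_-$.
\end{theorem}

\begin{proof}
Suppose that $z_+\in Z_+$ and $z_-\in Z_-$ are two such points. We will construct a polynomial that nearly vanishes on $Z_-$ and nearly equals a fixed polynomial $\Pi$ on $Z_+$, and then show that $Z$ is too large for this to be possible.

Let $\nu$ be a large integer, $M=\rho^{\nu J}$ and $r=\rho^{1/2}$. In this proof, $X\prec Y$ means $|X|\leq Cn^aY$ for an exponent $a$ that depends only on $d$. In particular, $a$ does not depend on $\nu$.

\smallskip
\emph{Step 1: An almost closed form.} For each $p\in\Sigma$ choose a linear form $L_p$ of norm at most one with $|L_p(z_\pm-p)|\geq c/\rho$ for both signs. Put $\Pi(z)=\prod_{p\in\Sigma}L_p(z-p)^\nu$. Then
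\begin{equation}\label{Pi}
|\Pi|\leq CM\ \text{ on }B(\rho),\qquad|\Pi|\leq Cs^\nu M\ \text{ on }B(\Sigma,4s),\qquad|\Pi(z_\pm)|\geq c/M.
\end{equation}
Choose a smooth $\varphi:\C^d\to[0,1]$ that equals one within distance $\tau^2/4$ of $Z_+$, vanishes within distance $\tau^2/4$ of $Z_-$, and has gradient at most $C\tau^{-2}$. On $B(\rho-2)\setminus B(\Sigma,3s)$ set $\alpha_j=\db_j\varphi/F$, which is understood to be zero near $Z$. By (R1) and Lemma~\ref{graph}(a),
\[
|\alpha_j|\leq C\tau^{-5}e^{-h},\qquad\db_i\alpha_j=\db_j\alpha_i.
\]
Let $\psi:\C^d\to[0,1]$ be a smooth cutoff that is supported in $B(\rho/2)\setminus B(\Sigma,3s)$, equals one on $B(\rho/4)\setminus B(\Sigma,4s)$, and has gradient at most $C/s$.

Fix a smooth probability density $b_0$ supported in $\{t\in\R^d:|t|\leq1/(2d)\}$, and put $b(z)=\int b_0(t)e^{it\cdot z/r}\,dt$. Then $|b|\geq1/3$ on $B(r)$. For $t\in\R^d$ with $|t|\leq1-1/r$, let $W_t(z)=b(z)e^{-it\cdot z}$. For every fixed $q$, integration by parts gives
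\begin{equation}\label{W}
|W_t(z)|\leq C_q(1+|z|/r)^{-q}e^{h(z)}.
\end{equation}
The functions $a_j^t=\psi\,\Pi\,W_t\,\alpha_j$ are smooth and compactly supported, and $a_j^t\prec M$. Moreover,
\begin{equation}\label{curl}
\db_ia_j^t-\db_ja_i^t=\Pi W_t\,(\alpha_j\db_i\psi-\alpha_i\db_j\psi)\prec s^\nu M.
\end{equation}
Here we use \eqref{Pi} on $B(\Sigma,4s)$, and \eqref{W} with a large $q$ outside $B(\rho/4)$. All these bounds are uniform in $t$.

\smallskip
\emph{Step 2: An almost holomorphic extension.} Write $z=(z_1,z')$ and define
\[
u_t(z)=\frac1\pi\int_\C\frac{a_1^t(\zeta,z')}{z_1-\zeta}\,dA(\zeta),\qquad I_t(z')=\int_\C a_1^t(\zeta,z')\,dA(\zeta).
\]
A smooth compactly supported function of one complex variable is the Cauchy transform of its $\db$-derivative. Hence \eqref{curl} gives
\begin{equation}\label{ut}
u_t\prec M,\qquad\db_ju_t-a_j^t\prec s^\nu M\quad(1\leq j\leq d).
\end{equation}
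Since $\int\db_1a_2^t\,dA=0$, it also gives $\db_2I_t\prec s^\nu M$. But $I_t$ vanishes for $|z_2|\geq\rho$, so the Cauchy formula in $z_2$ yields
\begin{equation}\label{It}
I_t\prec s^\nu M.
\end{equation}
This is the essential use of $d\geq2$. On $B(r)$ we have
\[
\frac{u_t(z)}{W_t(z)}=\frac1{\pi b(z)}\int_\C(\psi\Pi b\alpha_1)(\zeta,z')\,\frac{e^{-it_1(\zeta-z_1)}}{z_1-\zeta}\,dA(\zeta).
\]
This quotient does not depend on $t_2,\dots,t_d$, and its derivative in $t_1$ is $iI_t/(\pi W_t)$.

We now let $t$ depend on $z$, by setting $t_j(z)=(1-1/r)\tanh(\operatorname{Im}z_j)$. This map has bounded derivative, and $t(z)\cdot\operatorname{Im}z\geq h(z)-C$ on $B(r)$. Therefore $|F(z)/W_{t(z)}(z)|\leq C$ on $B(r)$. Define
\[
\Phi(z)=\psi(z)\Pi(z)\varphi(z)-F(z)\,\frac{u_{t(z)}(z)}{W_{t(z)}(z)},\qquad z\in B(r).
\]
By the chain rule and the identity $Fa_j^t/W_t=\psi\Pi\,\db_j\varphi$,
\[
\db_j\Phi=\Pi\varphi\,\db_j\psi-\frac F{W_t}\Big((\db_ju_t-a_j^t)+\frac i\pi I_t\,\db_jt_1\Big)\Big|_{t=t(z)}.
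\]
Thus \eqref{Pi}, \eqref{ut} and \eqref{It} show that $\Phi\prec M$ and $\db\Phi\prec s^\nu M$ on $B(r)$. Also, $\Phi=\Pi\varphi$ on $(Z\cap B(r))\setminus B(\Sigma,4s)$.

Take the iterated Cauchy integral of $\Phi$ over the distinguished boundary of $B(r)$. It is holomorphic, and by the Cauchy--Pompeiu formula in each variable it differs from $\Phi$ on $B(r/2)$ by at most $Cr\sup|\db\Phi|$. Let $P$ be its Taylor polynomial of degree $K$ at the origin, where $K$ is fixed so large that $r^{-K/2}\leq s^\nu$. Then
\begin{equation}\label{PhiP}
\Phi-P\prec s^\nu M\quad\text{on }B(\rho^{1/4}).
\end{equation}
Since $\varphi$ takes only the values $0$ and $1$ on $Z_0$, it follows that
\begin{equation}\label{idem}
P(P-\Pi)\prec s^\nu M^2\quad\text{on }\big(Z\cap B(\rho^{1/4})\big)\setminus B(\Sigma,4s).
\end{equation}

\smallskip
\emph{Step 3: The zero set is large.} Let $x\in B(\rho^{1/4}/2)$ be real, and put $L=\log^2n$. As $|\Sigma|\leq J$, there is a real point $x'$ within distance $CL$ of $x$ such that $B(x',L+1)$ misses $B(\Sigma,4s)$. This polydisc contains a zero of $F$. Otherwise $\log|F|$ would be pluriharmonic there, and Lemma~\ref{graph}(a) would give $\nm F\geq c\tau^2$ on $B(x',L)$. Averaging over the distinguished boundary of $B(x',L)$ would then give
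\[
0\geq\log|F(x')|\geq cL-C\log n,
\]
which is false.

So every real point of $B(\rho^{1/4}/2)$ is within $CL=o(\rho^{1/4})$ of the set in \eqref{idem}. By the first two inequalities in \eqref{poly}, the bound \eqref{idem} extends to all of $B(\rho^{1/4})$. By the third,
\[
|P(z_+)|\,|P(z_-)-\Pi(z_-)|\prec s^\nu M^2.
\]
By \eqref{par}, $s^\nu M^4\leq s^{\nu/2}$, and this is smaller than any prescribed power of $n$ when $\nu$ is large. For such $\nu$, \eqref{Pi} and \eqref{PhiP} show that both factors on the left are at least $c/M$. Hence $1\prec s^\nu M^4$, a contradiction.
\end{proof}

\subsection{Functions with almost the same modulus}
Let $\Gamma''$ be obtained from $\Gamma'$ by removing all points within distance $1/\rho$ of some coordinate of some point of $\Sigma$. Let $Y$ be the set of zeros of $F$ in $B(\rho^{1/4})$ that lie on $\Gamma''$-lines. Every point of $Y$ is at distance at least $1/\rho$ from $\Sigma$.

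\begin{lemma}\label{labels}
There is $C_0=C_0(d)$ with the following property. Suppose that $G\in\cB$ and
\begin{equation}\label{close}
|GG^*-FF^*|\leq\mu e^{2h}\ \text{ on }B(2\rho),\qquad\text{where }\mu\leq\gamma^{C_0}.
\end{equation}
Then either $\nm G\leq C\gamma^{-2}\mu$ on $Y$, or else $Y\neq\emptyset$ and on $Y$ we have $\nm{G^*}\leq C\gamma^{-2}\mu$ and $\nm G\geq c\gamma^2$.
\end{lemma}

\begin{proof}
Let $q$ be a zero of $F$ on a $\Gamma'$-line in direction $j$. By (R2), we have $|\partial_j(FF^*)(q)|=|\partial_jF(q)F^*(q)|\geq\gamma^2e^{2h(q)}$. Cauchy's estimate and \eqref{close} give the same bound for $GG^*$, up to a factor of two. By the product rule,
\begin{equation}\label{notboth}
\max\{\nm G(q),\nm{G^*}(q)\}\geq c\gamma^2.
\end{equation}

Now let $p\in Z_0$, and parametrize $Z$ near $p$ over a polydisc of radius $r_0=c\tau$ in $\C^{d-1}$, as in Lemma~\ref{graph}(b). The functions $e^{-h(p)}G$ and $e^{-h(p)}G^*$ pull back to holomorphic functions $g_1,g_2$ with $|g_i|\leq C$ and $|g_1g_2|\leq C^2\mu$. The functions $\log(C/|g_i|)$ are nonnegative and plurisuperharmonic, and their sum is at least $\log(1/\mu)$. So one of them has mean at least $\frac12\log(1/\mu)$ over the concentric polydisc of radius $r_0/4$. The mean value inequality on polydiscs of radius $r_0/2$ shows that this function is at least $\frac12\,4^{1-d}\log(1/\mu)$ throughout the polydisc of radius $r_0/4$. With $C_0=2\cdot4^d$, we conclude that $Z_0=Z_+\cup Z_-$, where
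\begin{align*}
Z_+&=\{p\in Z_0:\nm G\leq\gamma^3\text{ on }Z\cap B(p,2\tau^2)\},\\
Z_-&=\{p\in Z_0:\nm{G^*}\leq\gamma^3\text{ on }Z\cap B(p,2\tau^2)\}.
\end{align*}

The graph through any $p\in Z_0$ meets a $\Gamma'$-line at a point $q$ with $|q-p|\leq C\sigma\leq\tau^2$. By \eqref{notboth}, no point of $Z_+$ is within distance $\tau^2$ of a point of $Z_-$. Theorem~\ref{connected} now shows that $Y\subseteq Z_+$ or $Y\subseteq Z_-$. In the first case \eqref{notboth} gives $\nm{G^*}\geq c\gamma^2$ on $Y$. Since $\nm G\nm{G^*}\leq\mu$ on $Z$, we obtain $\nm G\leq C\gamma^{-2}\mu$ on $Y$. The second case is symmetric.
\end{proof}

We can now divide $G$ by $F$. Put $R=\rho^{1/8}$. In the next statement it is important that the error is linear in $\mu$ and in the deviation $D_0$.

\begin{theorem}\label{divide}
Suppose that $G\in\cB$ satisfies \eqref{close}, and that $\nm{G-\lambda F}\leq D_0$ on $B(2\rho)$ for some $\lambda\in\C$. Then one of the following holds.
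\begin{enumerate}[(i)]
\item There is a polynomial $p$ with $\|p\|_R\leq nD_0$ such that
\[
|G-\lambda F-pF|\leq\gamma^{-8}\mu+n^{-d-4}D_0\quad\text{on }B(R/2)\cap\R^d.
\]
\item We have $D_0\geq1/n$, and there is a polynomial $q$ with $\|q\|_R\leq n$ such that
\[
|G-qF^*|\leq\gamma^{-8}\mu+n^{-d-4}\quad\text{on }B(R/2)\cap\R^d.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We show that the first alternative of Lemma~\ref{labels} implies (i). In the second alternative we have $D_0\geq c\gamma^2\geq1/n$, since $G=G-\lambda F$ on $Y$. Applying the first case to $G^*$, with $\lambda=0$ and $D_0=1$, and conjugating then gives (ii).

Let $K$ be a large fixed integer, $U=G/F-\lambda$, and $\Omega=\Gamma''\cap\{|\zeta|\leq R\}$. By (R2), $|U|\leq\gamma^{-1}D_0$ on $\Omega^d$.

Consider an $\Omega$-line, and regard all functions on it as functions of its free variable $\zeta$. By Lemma~\ref{graph}(a), the zeros of $F$ with $|\zeta|\leq R^2$ are simple and $c\gamma$-separated, so there are at most $\gamma^{-3}$ of them. Choose a circle about the origin, of radius between $R^2/2$ and $3R^2/4$, at distance at least $\gamma^3$ from these zeros. On this circle $\nm F\geq c\gamma^4$, so $|U|\leq C\gamma^{-4}D_0$. If $V$ is the Cauchy integral of $U$ over the circle, then inside it
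\[
U(\zeta)=V(\zeta)+\sum_{y}\frac{G(y)}{F'(y)(\zeta-y)},
\]
where $y$ runs over the enclosed zeros. These belong to $Y$, so each residue is at most $C\gamma^{-3}\mu$. If $\zeta\in\Omega$, then $\nm F\geq\gamma$ at $\zeta$, so $|\zeta-y|\geq c\gamma$. The sum is therefore at most $C\gamma^{-7}\mu$ on $\Omega$. Moreover, $|V|\leq C\gamma^{-4}D_0$ for $|\zeta|\leq R^2/4$. Replacing $V$ by its Taylor polynomial, we find that on the grid points of each $\Omega$-line, $U$ differs from a polynomial of degree less than $K$ by at most
\[
\delta:=C\big(\gamma^{-7}\mu+\gamma^{-4}R^{-K}D_0\big).
\]

The set $\Gamma\setminus\Gamma''$ is covered by boundedly many discs of radius $1/\rho$. Hence every disc of radius $\rho^{-1/2}$ in $\{|\zeta|\leq R\}$ meets $\Omega$. Choose $K$ points of $\Omega$ at mutual distances at least $R/(2K)$, and let $\mathcal I_j$ be Lagrange interpolation at these points in the $j$-th variable. The Lagrange basis is bounded by $C$ on $\{|\zeta|\leq R\}$. Thus $|U-\mathcal I_jU|\leq C\delta$ on $\Omega^d$ for every $j$. By telescoping, the polynomial $p=\mathcal I_1\cdots\mathcal I_dU$ satisfies
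\[
|U-p|\leq C\delta\ \text{ on }\Omega^d,\qquad\|p\|_R\leq C\gamma^{-1}D_0\leq nD_0.
\]

The function $E=G-\lambda F-pF$ is holomorphic, with $\nm E\leq C\delta$ on $\Omega^d$ and $\nm E\leq C\gamma^{-1}D_0$ on $B(R)$. Fix a real $x\in B(R/2)$. For each $j$ choose $K$ points of $\Omega$ within distance $C\rho^{-1/2}$ of $x_j$ and at mutual distances at least $\rho^{-1/2}$. On the resulting product grid, $E$ differs from its Taylor polynomial at $x$ of degree $K-1$ by at most $C\gamma^{-1}\rho^{-K/2}D_0$. Interpolating this polynomial on the grid gives
\[
|E(x)|\leq C\delta+C\gamma^{-1}\rho^{-K/2}D_0.
\]
This proves (i) once $K$ is so large that $R^{-K}\leq n^{-d-5}$.
\end{proof}

\section{Random images}\label{random}

We return to the Gaussian array $f$ and to $F(z)=\widehat f(z/n)$. For real $x$, put
\[
F_x=\rho^{-d-1}F(x+\cdot).
\]
The law of $F_x$ does not depend on $x$.

\subsection{Regularity in every window}

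\begin{lemma}\label{jets}
Fix an integer $q$. Let $p_1,\dots,p_q\in B(2\rho)$ be at mutual distances at least $t$, where $0<t\leq1$. Choose any $M$ of the $q(d+1)$ random variables $e^{-h(p_i)}F_0(p_i)$ and $e^{-h(p_i)}\partial_jF_0(p_i)$. The probability that all of them have modulus at most $\lambda$ is at most $\big(\lambda(\rho/t)^{C_2q}\big)^{2M}$.
\end{lemma}

\begin{proof}
The listed variables are the image of the standard complex Gaussian vector $\sqrt Nf$ under a complex linear map. It suffices to find a right inverse of this map with norm at most $(\rho/t)^{C_2q}$. Indeed, the covariance is then at least $(\rho/t)^{-2C_2q}$ times the identity, and the claim follows by bounding the density.

Let $a=\lfloor n/(10d\rho)\rfloor$ and $X_j(z)=e^{iaz_j/n}$. On $B(2\rho)$ we have
\[
|X_j|\leq2,\qquad|X_j(z)-X_j(z')|\geq c|z_j-z_j'|/\rho.
\]
Fix $i$, and choose a corner $k^0$ of $\Lambda$ with $|e^{ik^0\cdot p_i/n}|=e^{h(p_i)}$. Take a cube $I$ of $(a+1)^d$ lattice points within distance $(2q+1)a$ of $k^0$ such that $I+a\{0,\dots,2q\}^d\subseteq\Lambda$. Let $\Psi_0$ be the average of $e^{ik\cdot z/n}$ over $k\in I$. At $p_i$ the exponents in this average differ from one another by at most $1/5$, so $\nm{\Psi_0}(p_i)\geq c$. Also $\nm{\nabla\Psi_0}\leq1$, and the coefficients of $\Psi_0$ have $\ell_2$ norm $(a+1)^{-d/2}\leq C\rho^{d/2}N^{-1/2}$.

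For each $i'\neq i$ choose a coordinate $j(i')$ in which $p_i$ and $p_{i'}$ differ by at least $t$. If $L$ is affine, the function
\[
\Psi=\Psi_0\cdot L(X_1,\dots,X_d)\prod_{i'\neq i}\big(X_{j(i')}-X_{j(i')}(p_{i'})\big)^2
\]
comes from an array in $\C^\Lambda$ and vanishes, together with its gradient, at each $p_{i'}$. The product is at least $c(t/\rho)^{2q}$ in modulus at $p_i$. We can therefore give $e^{-h(p_i)}(\Psi(p_i),\nabla\Psi(p_i))$ any prescribed value of norm at most one, using an $L$ whose coefficients are at most $C(\rho/t)^{4q+1}$. Multiplying by $\rho^{d+1}\sqrt N$ and summing over $i$ gives the right inverse.
\end{proof}

\begin{proposition}\label{isregular}
For each real $x$, the probability that $F_x$ belongs to $\cB$ but is not regular is at most $Cn^{-A-d-1}$.
\end{proposition}

\begin{proof}
We may take $x=0$. Suppose that $F_0\in\cB$ fails (R1). By considering a maximal separated set, we find $J$ points of $B(\rho)$, at mutual distances at least $s$, where $\nm{F_0}+\nm{\nabla F_0}<\tau$. Move them to a fixed $\tau$-net of $B(\rho)$ with at most $(C\rho/\tau)^{2d}$ elements. The new points are $s/2$-separated, and the same inequality holds there with $C\tau$ in place of $\tau$. By Lemma~\ref{jets}, this has probability at most
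\[
(C\rho/\tau)^{2dJ}\big(C\tau(2\rho/s)^{C_2J}\big)^{2(d+1)J}\leq\big(\tau^2s^{-C_3J}\big)^J\leq\tau^J,
\]
for a suitable $C_3=C_3(d)$.

There are $2d+1$ types of violation of (R2): one at points of $\Gamma^d$, and two on lines in each direction. Suppose that (R2) fails. Starting from $\Gamma$, repeatedly pick a violation whose grid coordinates are all still present, and delete these coordinates and their conjugates. Each step deletes at most $2d$ values. As $J\geq2d(2d+1)l$, we obtain $l$ violations of the same type. By construction, these $l$ points and their conjugates are at mutual distances at least $\sigma$.

If the violations are on lines, move their free coordinates to a fixed $\gamma$-net. There are at most $(C\rho/\sigma)^{2d}(C\rho/\gamma)^2$ possibilities for each point. Since $\nm{F_0^*}(z)=\nm{F_0}(\bar z)$, each violation forces two of the variables in Lemma~\ref{jets} to be at most $C\gamma$. If the violations are in $\Gamma^d$, no net is needed, and each forces one variable to be at most $\gamma$. In either case Lemma~\ref{jets}, applied to at most $2l$ points, bounds the probability by $(\gamma^2\sigma^{-C_3l})^l\leq\gamma^l$, after enlarging $C_3(d)$ if necessary. The result follows from \eqref{par}.
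\end{proof}

\subsection{Leakage through the boundary of the support}
Put $m=\lfloor nR^{-1/2}\rfloor$. We will use twice the following consequence of aliasing. If a trigonometric polynomial in $q$ variables has degree at most $2n$ in each, then its mean square over the uniform grid of $(2n+1)^q$ points is at most $2^q$ times its squared $L_2$ norm. If the degree is at most $n$, the mean square equals the squared norm.

\begin{proposition}\label{leak}
With probability at least $1-n^{-A-1}$, all arrays $u,v$ supported in $\{|k|\leq m\}$ satisfy
\[
\sum_k|k|\big(|u_k|^2+|v_k|^2\big)\leq Cn\sum_{k\notin\Lambda}|(u*f+v*f^*)_k|^2.
\]
\end{proposition}

\begin{proof}
Let $y=u*f+v*f^*$. By symmetry among the $2d$ faces of $\Lambda$, it is enough to show that, outside an event of superpolynomially small probability,
\begin{equation}\label{face}
\sum_{k_1>0}k_1\big(|u_k|^2+|v_k|^2\big)\leq Cn\sum_{k_1>n}|y_k|^2.
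\end{equation}
Let $\Theta$ be the uniform grid of $(2n+1)^{d-1}$ points in $\T^{d-1}$. For an array $g$, write $\widetilde g_b(\theta)=\sum_{k'}g_{(b,k')}e^{ik'\cdot\theta}$. By unitarity of the discrete Fourier transform, the variables $\xi_b(\theta)=\sqrt{2n+1}\,\widetilde f_b(\theta)$, for $|b|\leq n$ and $\theta\in\Theta$, are independent standard complex Gaussians. For $1\leq a\leq m$,
\begin{equation}\label{hankel}
\sqrt{2n+1}\,\widetilde y_{n+a}(\theta)=\sum_{b=a}^m\Big(\widetilde u_b(\theta)\,\xi_{n+a-b}(\theta)+\widetilde v_b(\theta)\,\overline{\xi_{b-a-n}(\theta)}\Big).
\end{equation}

Let $x$ be the vector with entries $\sqrt{k_1}\,u_k$ and $\sqrt{k_1}\,v_k$, for $k_1>0$ and $|k|\le m$. Define
\[
S_\theta x=\big(\sqrt b\,\widetilde u_b(\theta),\sqrt b\,\widetilde v_b(\theta)\big)_{b=1}^m\in\C^{2m}.
\]
Then $\|S_\theta\|^2=(2m+1)^{d-1}$, and the average of $S_\theta^*S_\theta$ over $\Theta$ is the identity. The right side of \eqref{hankel} is the $a$-th entry of $T_\theta S_\theta x$, where $T_\theta$ is the $m\times2m$ matrix whose two blocks have entries
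\[
b^{-1/2}\xi_{n+a-b}(\theta)\mathbf 1_{a\leq b}\qquad\text{and}\qquad b^{-1/2}\overline{\xi_{b-a-n}(\theta)}\mathbf 1_{a\leq b}.
\]
The matrices $T_\theta$ are independent. Within one row, or within one column, the nonzero entries of $T_\theta$ are independent and centered. Column $b$ of each block has $b$ nonzero entries of variance $1/b$. Hence $\E T_\theta^*T_\theta=I$, while $\E T_\theta T_\theta^*$ is diagonal with entries at most $2(1+\log m)$.

By Theorem~\ref{tropp}(a), the event $\|T_\theta\|>\log^2n$ has superpolynomially small probability. Let $T'_\theta$ be zero on this event and $T_\theta$ otherwise. By the Cauchy--Schwarz inequality, $\E\,T_\theta'^*T'_\theta\geq\frac12I$. The matrix
\[
\mathcal Y=\frac1{|\Theta|}\sum_{\theta\in\Theta}S_\theta^*T_\theta'^*T'_\theta S_\theta
\]
has expectation at least $\frac12I$. It is a sum of independent positive semidefinite matrices, each of norm at most $C(m/n)^{d-1}\log^4n\leq R^{-1/4}$. Theorem~\ref{tropp}(b) gives $\mathcal Y\geq\frac14I$ outside an event of superpolynomially small probability. In that case
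\[
\tfrac14\|x\|^2\leq\frac{2n+1}{|\Theta|}\sum_{\theta\in\Theta}\sum_{a=1}^m|\widetilde y_{n+a}(\theta)|^2\leq2^{d-1}(2n+1)\sum_{k_1>n}|y_k|^2,
\]
which is \eqref{face}.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{The good event}
Let $\mathcal X$ be a cubic grid in $\R^d$ that is invariant under $2\pi n\Z^d$ and has spacing between $R/8$ and $R/4$. Fix a smooth partition of unity $(\chi_x)_{x\in\mathcal X}$, consisting of translates of one nonnegative function, such that $\chi_x$ is supported in $B(x,R/2)\cap\R^d$ and its derivatives of order $j$ are $O(R^{-j})$.

The values $\xi$ of $\widehat f$ on the uniform grid of $N$ points in $\T^d$ are independent standard complex Gaussians. With probability at least $1-n^{-A}$, all of the following hold.
\begin{enumerate}[(E1)]
\item $|F|\leq\log n$ on $\R^d$.
\item The grid averages of $|\xi|^2$, $\xi^2$, $|\xi|^4$, $\xi^4$ and $\xi^3\bar\xi$ are within $1/100$ of their expectations $1,0,2,0,0$.
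\item $F_x$ is regular for every $x\in\mathcal X$.
\item The conclusion of Proposition~\ref{leak} holds.
\end{enumerate}
Indeed, (E1) follows from the Gaussian tail bound on a net of polynomial size, and (E2) follows from Markov's inequality with a high moment. By (E1) and Lemma~\ref{kernel}, every $F_x$ belongs to $\cB$. So (E3) follows from Proposition~\ref{isregular}, since $\mathcal X$ has at most $Cn^d$ points in a period. We work on this event from now on.

Let $g\in\C^\Lambda$, let $\eta=\eta(g)$, and put
\[
H=GG^*-FF^*,\qquad\cE=\min\big\{\big||G|-|F|\big|,|H|\big\}\quad\text{on }\R^d.
\]
Then $\|\cE\|=\eta$, and on $\R^d$
\begin{equation}\label{Ebounds}
|G|\leq|F|+1+\cE,\qquad|H|\leq\cE\max\{1,|G|+|F|\}.
\end{equation}
If $\eta>1$, then $\|g\|\leq4\eta$, and both upper bounds are trivial, with $u=v=0$. So we assume that $\eta\leq1$, and hence $\|g\|\leq4$.

Both theorems are unchanged if $g$ is replaced by $g^*$. We may therefore assume that $g$ is at least as close to $\C f$ as to $\C f^*$. Let $\lambda f$ be the orthogonal projection of $g$ onto $\C f$. Then $|\lambda|\leq C$ and
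\[
D:=\|g-\lambda f\|\leq\dist(g,[f]).
\]

\subsection{From local to global}

\begin{proposition}\label{glue}
There are arrays $u,v$ supported in $\{|k|\leq m\}$ such that
\begin{equation}\label{glued}
\|g-\lambda f-u*f-v*f^*\|\leq\delta,\qquad\text{where }\delta:=n^{\vp/4}\eta+n^{-1}D,
\end{equation}
and
\begin{equation}\label{half}
\sum_k|k|\big(|u_k|^2+|v_k|^2\big)\leq Cn\delta^2.
\end{equation}
\end{proposition}

\begin{proof}
For $x\in\mathcal X$, let $e_x=(\int_{\R^d}\cE^2w_x)^{1/2}$ be the local misfit. By Lemma~\ref{kernel}, \eqref{Ebounds}, (E1) and the Cauchy--Schwarz inequality, on $B(x,2\rho)$ we have
\begin{equation}\label{locbd}
\nm G\leq C(\rho^d\log n+\rho^{d/2}e_x),\qquad|H|e^{-2h}\leq Ce_x(\rho^{d/2}\log n+e_x).
\end{equation}
We claim that there are polynomials $p_x,q_x$ with $|p_x|+|q_x|\leq Cn^{d+2}D$ on $B(x,R)$ and
\begin{equation}\label{locdec}
|G-\lambda F-p_xF-q_xF^*|\leq\gamma^{-C_0-9}e_x+n^{-2}D\quad\text{on }B(x,R/2)\cap\R^d.
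\end{equation}

If $e_x>\gamma^{C_0}$, take $p_x=q_x=0$. By \eqref{locbd}, the left side of \eqref{locdec} is then at most $\rho^{d+1}(1+e_x)\leq\gamma^{-C_0-1}e_x$.

If $e_x\leq\gamma^{C_0}$, then \eqref{locbd} shows that $G_x=\rho^{-d-1}G(x+\cdot)$ belongs to $\cB$, and that $F_x,G_x$ satisfy \eqref{close} with $\mu=e_x$. Apply Theorem~\ref{divide} with $D_0=n^dD$, and recall that $\rho^{d+1}\leq\gamma^{-1}\leq n$. In case (i), take $p_x=p(\cdot-x)$ and $q_x=0$. In case (ii), take $p_x=-\lambda$ and $q_x=q(\cdot-x)$; the required bounds then follow from $n^{d+1}D\geq1$. This proves the claim.

Make these choices periodically in $x$, and put $U=\sum_x\chi_xp_x$ and $V=\sum_x\chi_xq_x$. The supports of the $\chi_x$ have bounded overlap, and $\sum_{x\in\mathcal X}R^dw_x\leq C\rho^d$. Squaring \eqref{locdec} and summing over a period therefore gives
\[
\|G-\lambda F-UF-VF^*\|\leq C\rho^{d/2}\gamma^{-C_0-9}\eta+Cn^{-2}D.
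\]
By Cauchy's estimates, the derivatives of $U$ and $V$ of order $j$ are $O(R^{-j}n^{d+2}D)$. Let $u,v$ be their Fourier coefficients with $|k|\leq m$. The discarded terms have frequencies $|k|/n>R^{-1/2}$, so by Parseval's identity they have norm $O(R^{-j/2}n^{d+2}D)$ for every fixed $j$. Taking $j$ large, and using (E1) and \eqref{par}, we obtain \eqref{glued}.

Finally, $g-\lambda f$ vanishes outside $\Lambda$. By \eqref{glued}, the part of $u*f+v*f^*$ outside $\Lambda$ has norm at most $\delta$. Now (E4) gives \eqref{half}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Put $a=\lambda+u_0$, $b=v_0$ and $G_1=aF+bF^*$. By Proposition~\ref{glue} and (E1),
\[
\|G-G_1\|\leq\delta_1:=C\sqrt n\,(\log n)\,\delta.
\]
We claim that
\begin{equation}\label{almost}
\dist(g,[f])\leq C(\log n)(\eta+\delta_1).
\end{equation}
Since $\|g\|\leq4$, we may assume that $\delta_1\leq1$. By (E2), $\|G_1\|^2\geq\frac12(|a|^2+|b|^2)$, so $a$ and $b$ are bounded. On $\R^d$, consider
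\[
H_1:=|G_1|^2-|F|^2=(|a|^2+|b|^2-1)|F|^2+2\operatorname{Re}(a\bar bF^2).
\]
We have $|G_1|+|F|\leq C\log n$. Treating separately the points where $|G|+|F|\geq1$ and those where $|G|+|F|<1$, we get $|H_1|\leq C(\log n)(\cE+|G-G_1|)$. On the other hand, (E2) shows that the mean square of $H_1$ over the grid of $N$ points is at least $(|a|^2+|b|^2-1)^2+|ab|^2$. The aliasing bound therefore gives
\[
\big||a|^2+|b|^2-1\big|+|ab|\leq\delta_2:=C(\log n)(\eta+\delta_1).
\]
If $\delta_2>1/2$, then \eqref{almost} is trivial. Otherwise one of $|a|,|b|$ is at most $C\delta_2$ and the other is within $C\delta_2$ of one, which again gives \eqref{almost}.

Substituting the values of $\delta_1$ and $\delta$, we arrive at
\[
\dist(g,[f])\leq C(\log n)^2\big(n^{1/2+\vp/4}\eta+n^{-1/2}D\big).
\]
As $D\leq\dist(g,[f])$, the last term can be absorbed into the left side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
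We have just shown that $D\leq n^{1/2+\vp}\eta\leq n\eta$, so $\delta\leq2n^{\vp/4}\eta$. Add $\lambda$ to the central coefficient $u_0$ in Proposition~\ref{glue}. This does not change the sum in \eqref{half}, and both estimates follow. The support condition holds because $m\leq n^{1-\vp_4/16}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Let $g$ be the restriction to $\Lambda$ of the translate $k\mapsto f_{k-e_1}$. The unrestricted translate has the same Fourier modulus as $f$, so
\[
\big\||\widehat g|-|\widehat f|\big\|^2\leq\sum_{k_1=n}|f_k|^2.
\]
The right side has mean $1/(2n+1)$. By the law of large numbers, it is at most $1/n$ with probability tending to one. Also $\|f\|$ and $\|g\|$ tend to one in probability, while $\E|\langle g,f\rangle|^2$ and $\E|\langle g,f^*\rangle|^2$ are at most $2/N$. Hence $\dist(g,[f])\to\sqrt2$ in probability, and $\kappa(f)\geq\sqrt n$ with probability tending to one.
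\end{proof}

\section{Open problems}\label{open}

Theorem~\ref{main} identifies the exponent of $\kappa(f)$, but not its exact order. Our proof loses a small power of $n$ in each window.

\begin{question}
Is $\kappa(f)\leq C\sqrt n$ with high probability? Can the factor $n^\vp$ in the first estimate of Theorem~\ref{structure} be replaced by a power of $\log n$?
\end{question}

The local theory of Section~\ref{local} is deterministic, whereas Section~\ref{random} uses the complex Gaussian distribution in both of its parts.

\begin{question}
Do Theorems~\ref{main} and~\ref{structure} hold for real Gaussian entries, or for independent random signs?
\end{question}

Our results show that any least squares solution recovers $f$ below the critical noise level. They do not say how to compute one.

\begin{question}
Is there an algorithm, with running time $n^{d+o(1)}$, that recovers $f$ up to an error $o(1)$ from data with arbitrary noise of norm $n^{-1/2-\vp}$?
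\end{question}

\end{document}
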